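\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pbp}{\p\bar\p}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ex}[prop]{Example}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\title[Singular Sets for the Complex Monge-Amp\`ere Equation]
{Singular Sets of Solutions to the Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all singular sets of solutions to $\det(\pbp u)=1$ in the natural domain of definition of the complex Monge-Amp\`ere operator. A closed subset of a pseudoconvex domain in $\bC^n\,(n\geq2)$ is such a set if and only if it has no compact connected component. We also show that every local maximum set in $\bC^n$ is the singular set of a locally bounded entire solution, and that a continuous pluripotential and viscosity solution can be singular exactly on a smooth real arc with an interior endpoint.
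\end{abstract}
\maketitle

\section{Introduction}

Weak solutions of the complex Monge-Amp\`ere equation can be singular even when the density is constant. Throughout this paper $n\geq 2$, and we study
\begin{equation}\label{maineq}
\det\left(\pbp u\right)=1
\end{equation}
on a domain $\Omega\subset\bC^n$. Bedford and Taylor \cite{BT,BT2} gave a meaning to the left-hand side for locally bounded plurisubharmonic functions. Cegrell \cite{Ceg} and B\l{}ocki \cite{Blo2} then identified the largest class $\cD(\Omega)$ to which the operator extends continuously along decreasing sequences. By a \emph{solution} we mean a function in $\cD(\Omega)$ satisfying \eqref{maineq}. Its \emph{singular set} $\Sing(u)$ consists of the points of $\Omega$ near which $u$ is not smooth.

Much is now known about how rough a solution can be. We ask where it can be rough: which closed sets occur as $\Sing(u)$? In the examples known to us the singularities run along complex curves, and one might expect the answer to involve the complex structure. It turns out to be purely topological.

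\begin{theo}\label{main1}
Let $\Omega\subset\bC^n$ be a pseudoconvex domain, possibly $\bC^n$ itself, and let $S$ be a relatively closed subset of $\Omega$. There is a solution $u$ to \eqref{maineq} on $\Omega$ with $\Sing(u)=S$ if and only if $S$ has no compact connected component.
\end{theo}

For instance, a real half-line, a totally real plane, and any properly embedded wild curve are singular sets of entire solutions. The solutions that we construct for Theorem \ref{main1} are locally decreasing limits of smooth solutions. They are unbounded near $S$, though only mildly: locally $u\geq -C-\log(1-\Psi)$ with $\Psi$ negative and plurisubharmonic.

Our other two theorems concern solutions in the sense of Bedford and Taylor. A closed set $S\subset\bC^n$ is a \emph{local maximum set} if
$$\sup_{S\cap K}v=\sup_{S\cap\p K}v$$
for every compact $K\subset\bC^n$ and every $v$ plurisubharmonic near $S\cap K$. Examples are analytic sets without isolated points, closed unions of such sets, and complements of pseudoconvex open sets (see \cite{Slo}).

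\begin{theo}\label{main2}
For every local maximum set $S\subset\bC^n$ there is a locally bounded solution $u\geq0$ to \eqref{maineq} on $\bC^n$ such that
$$\Sing(u)=S=\Big\{p\in\bC^n\,\Big|\,\liminf_{z\to p}u(z)=0\Big\}.$$
Moreover, $u$ is discontinuous at a dense set of points of $S$.
\end{theo}

In particular, every pseudoconvex open set is the exact region of smoothness of a locally bounded entire solution.

The local maximum property is not necessary, even for continuous solutions. Let $B_r$ denote the ball of radius $r$ about the origin of $\bC^n$.

\begin{theo}\label{main3}
Let $E\subset\bC$ be a closed set with no compact connected component. There are a function $g\in C_c^\infty(\bC)$, as small as we like in $C^1$, and a pluripotential and viscosity solution $u\in C(\ol{B_1})$ to \eqref{maineq} such that
$$\Sing(u)=B_1\cap\left\{(\zeta,g(\zeta),0,\dots,0)\,\big|\,\zeta\in E\right\}.$$
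\end{theo}

\begin{ex}\label{exa1}
Take $E=[0,\infty)$. In every dimension $n\geq 2$ we obtain a continuous solution on $B_1$ whose singular set is a smooth real arc joining an interior point to the boundary.
\end{ex}

By Theorem \ref{main1}, a nonempty singular set has Hausdorff dimension at least one, and Example \ref{exa1} attains this bound. The example has no analogue for the real equation $\det D^2u=1$. There, Caffarelli's localization theorem \cite{Caf} places every singular point in the interior of a segment of singular points. We stress that Theorems \ref{main2} and \ref{main3} give sufficient conditions. We do not obtain a full characterization within the locally bounded class or the continuous class.

Let us recall the earlier work. The examples of B\l{}ocki \cite{Blo1} and He \cite{He}, which are modeled on Pogorelov's, are singular along complex subspaces. J. Wang and W. Wang \cite{WW1} found a solution that fails to be Dini continuous along a hyperplane, and entire toric solutions with arbitrarily small H\"older exponents. Their paper is the starting point of ours. In the sequel \cite{WW2} they superposed poles of harmonic functions and applied a partial Legendre transform. This produced, among other examples, a bounded solution that is nowhere differentiable and a continuous solution whose Laplacian has a singular part. Thus discontinuous solutions, and the failure of partial regularity for bounded solutions, are due to them. These constructions rely on a symmetry. The minimum sets of subsolutions, which serve as models of singular sets, were studied by Dinew and Dinew \cite{DD} and by Collins and Mooney \cite{CM}.

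On the regularity side, B\l{}ocki and Dinew \cite{BD} proved that solutions in $W^{2,p}_{loc}$ with $p>n(n-1)$ are smooth, and the critical exponent was reached in \cite{WWZ}. Solutions in $C^{1,\alpha}$ with $\alpha>1-\frac2n$ are smooth by \cite{DHH}. Estimates of Pogorelov type under additional hypotheses were obtained in \cite{CHS,HLT}. For stable minimal hypersurfaces, a theorem prescribing the singular set was proved by Simon \cite{Sim}, who is free to perturb the ambient metric. Here the equation is fixed.

Our construction uses no symmetry. Take a smooth solution on a ball and an analytic disc that crosses the boundary sphere. If the boundary values are lowered where the disc meets the sphere, then subharmonicity forces the solution down along the disc. If the closed disc is a \emph{complete pluripolar} set, the effect away from the disc can be made arbitrarily small. Such discs were discovered by Levenberg, Martin, and Poletsky \cite{LMP}, and they can be made to follow any path. We repeat this operation infinitely often. Smoothness off the desired set is preserved by Savin's small perturbation theorem \cite{Sav}, which was applied to \eqref{maineq} earlier by Y. Wang \cite{WangY}.

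{\it Organization.} Section \ref{sec2} collects the known results that we use. Section \ref{sec3} describes the perturbation along a disc. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{sec4}, and Theorem \ref{main3} in Section \ref{sec5}.

\section{Preliminary}\label{sec2}

We write $\bD_r$ for the disc of radius $r$ about $0\in\bC$, and $\bD=\bD_1$. Lebesgue measure is denoted by $dV$ or $|\cdot|$. The Monge-Amp\`ere measure is normalized so that $\MA(u)=\det(\pbp u)\,dV$ for smooth $u$. A \emph{subsolution} is a locally bounded plurisubharmonic function with $\MA(u)\geq dV$.

We use the following facts from \cite{BT,BT2} about locally bounded plurisubharmonic functions. The operator $\MA$ is superadditive. It is continuous along decreasing sequences, and along sequences that increase almost everywhere. The maximum of two subsolutions is a subsolution. Finally, the \emph{comparison principle} holds: if $v,w$ are bounded and plurisubharmonic on a bounded open set $U$, with $\MA(v)\geq\MA(w)$ and $\limsup_{z\to\p U}(v-w)\leq0$, then $v\leq w$.

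By \cite{EGZ,GLZ}, a locally bounded plurisubharmonic function $u$ is a subsolution exactly when $\operatorname{tr}(H\pbp u)\geq n$ as a distribution for every positive Hermitian matrix $H$ with $\det H=1$. Hence subsolutions form a convex set. A continuous solution is also a viscosity solution (see \cite{EGZ} or \cite[Section 2]{WW2}).

\begin{defi}[\cite{Blo2,Ceg}]
A plurisubharmonic function $u$ belongs to $\cD(\Omega)$ if there is a Radon measure $\MA(u)$ with the following property: whenever smooth plurisubharmonic functions $u_j$ decrease to $u$ on an open subset of $\Omega$, the measures $\MA(u_j)$ converge weakly to $\MA(u)$ there.
\end{defi}

Membership in $\cD$ is a local property.

\begin{lem}\label{classD}
Let $u,v,\Psi$ be plurisubharmonic on $\Omega$.
\begin{enumerate}
\item If $u\in\cD(\Omega)$ and $v\geq u$, then $v\in\cD(\Omega)$ \cite{Blo2}.
\item If $\Psi<0$, then $-\log(1-\Psi)\in\cD(\Omega)$ \cite{Blo3}.
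\item If $u\in\cD(\Omega)$, then $\MA(\max\{u,v\})=\MA(u)$ on $\{u>v\}$ \cite{NP}.
\end{enumerate}
\end{lem}

Part (2) is the case $\chi(t)=-\log(1-t)$ of the result of \cite{Blo3}. It states that $\chi\circ\Psi\in\cD$ if $\chi$ is negative, convex and increasing with $\int_{-\infty}^{-1}(-\chi)^{n-2}(\chi')^2\,dt<\infty$.

\begin{lem}[Dirichlet problem]\label{dirichlet}
Let $B$ be a ball.
\begin{enumerate}
\item Every $\varphi\in C^\infty(\p B)$ is the boundary value of a unique solution in $C^\infty(\ol B)$ \cite{CKNS}.
\item For every measurable $N\subset B$ there is a plurisubharmonic $\rho\in C(\ol B)$ with $\MA(\rho)=\mathbf 1_N\,dV$ and $-C_B|N|^{\frac1{2n}}\leq\rho\leq0$ \cite{CP}.
\end{enumerate}
\end{lem}

\begin{lem}[small perturbations \cite{Sav}]\label{savin}
Let $v$ be a smooth solution on an open set $U$, and let $K\subset U$ be compact. There are $\sigma=\sigma(v,U,K)>0$ and $C>0$ such that every continuous solution $w$ on $U$ with $|w-v|\leq\sigma$ is smooth near $K$ and satisfies $|D^2w|\leq C$ on $K$.
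\end{lem}

\begin{proof}
For Hermitian $A$, let $\det_+A=\det A$ if $A\geq0$, and $\det_+A=0$ otherwise. Then $\phi=w-v$ is a viscosity solution of $\det_+(\pbp v+\pbp\phi)=1$. This equation is degenerate elliptic and is satisfied by $\phi=0$. Locally in $z$ it is smooth and uniformly elliptic near $D^2\phi=0$. Under these conditions, \cite[Theorem 1.1]{Sav} gives interior $C^{2,\alpha}$ bounds for viscosity solutions of sufficiently small supremum norm. Apply it on finitely many balls covering $K$, and then use the Schauder estimates.
\end{proof}

The next lemma is the usual balayage.

\begin{lem}\label{balayage}
Let $V$ be a subsolution near a closed ball $\ol B$. Let $U_k\in C^\infty(\ol B)$ be solutions whose boundary values decrease to $V|_{\p B}$. Put $\hat V=\lim U_k$ in $B$ and $\hat V=V$ elsewhere. Then $\hat V\geq V$ is a subsolution, and it is a solution in $B$. If $V$ is a solution, then $\hat V=V$.
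\end{lem}

\begin{proof}
By comparison, $U_k$ decreases and $U_k\geq V$. So the limit is a solution in $B$, and its upper limit at any $z\in\p B$ is at most $V(z)$. Therefore $\hat V$ is plurisubharmonic. It is a subsolution because $|\p B|=0$. The last assertion follows by comparison on a slightly larger ball.
\end{proof}

A set is \emph{complete pluripolar} if it is the $-\infty$ locus of a plurisubharmonic function on $\bC^n$. It is \emph{locally complete pluripolar} if it has such a description near each of its points.

\begin{lem}[Col\c{t}oiu \cite{Col}]\label{coltoiu}
If $Z\subset\bC^n$ is closed and locally complete pluripolar, then $Z=\{\psi=-\infty\}$ for a plurisubharmonic function $\psi$ on $\bC^n$ that is smooth outside $Z$.
\end{lem}

\begin{lem}[Poletsky \cite{Pol}]\label{poletsky}
Let $\phi$ be bounded and upper semi-continuous on an open set $U\subset\bC^n$. Then the function
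$$z\mapsto\inf_f\frac1{2\pi}\int_0^{2\pi}\phi\big(f(e^{it})\big)\,dt$$
is plurisubharmonic on $U$. Here $f$ runs over the maps holomorphic near $\ol\bD$ with $f(\ol\bD)\subset U$ and $f(0)=z$.
\end{lem}

\section{Perturbation along complete pluripolar discs}\label{sec3}

By a \emph{disc} we mean a continuous map $f:\ol\bD\to\bC^n$ that is holomorphic in $\bD$. We begin with the example of Levenberg, Martin, and Poletsky, and include its short proof.

\begin{lem}[\cite{LMP}]\label{lmp}
There is $\Lambda\in C^\infty(\ol\bD)$, holomorphic in $\bD$, such that
$\Gamma=\{(\zeta,\Lambda(\zeta),0,\dots,0)\,|\,\zeta\in\ol\bD\}$
is complete pluripolar.
\end{lem}

\begin{proof}
Let $m_1=1$, $m_{k+1}=4^km_k^2$, and $\Lambda(\zeta)=\sum_{k\geq1}e^{-m_k}\zeta^{m_k^2}$. This series converges in $C^\infty(\ol\bD)$. Denote its partial sums by $\Lambda_k$, and set
$$\phi_k(\zeta,w)=m_k^{-2}\log|w-\Lambda_k(\zeta)|,\qquad \phi=\sum_{k\geq1}2^{-k}\max\{\phi_k,-2^k\}.$$
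The $\phi_k$ are locally uniformly bounded above on $\bC^2$. On the graph of $\Lambda$ we have $|w-\Lambda_k|\leq2e^{-m_{k+1}}$, so $\phi_k\leq-2^k$ and $\phi=-\infty$. If $|\zeta|\leq1$ and $w\neq\Lambda(\zeta)$, then $\phi_k\to0$. If $|\zeta|>1$, the last term of $\Lambda_k$ dominates and $\phi_k\to\log|\zeta|$. Thus $\phi$ is plurisubharmonic and finite off the graph. Now take the maximum of $\phi(z_1,z_2)$ and $\log|z_3|,\dots,\log|z_n|$.
\end{proof}

\begin{lem}\label{discs}
Every disc is a uniform limit of discs whose images are complete pluripolar and avoid a given finite set.
\end{lem}

\begin{proof}
We may assume that the disc $f$ is polynomial with nonconstant first component. For $\kappa>0$, the map $F(\zeta,w)=f(\zeta)+(0,\kappa w)$ from $\bC\times\bC^{n-1}$ to $\bC^n$ is a finite branched covering. Let $\psi$ be given by Lemma \ref{coltoiu} for $\Gamma$. Its direct image $z\mapsto\sum_{F(x)=z}\psi(x)$, with multiplicities, is plurisubharmonic and equals $-\infty$ exactly on $F(\Gamma)$. This set is the image of the disc $f+\kappa\Lambda e_2$, which tends to $f$ as $\kappa\to0$. Since $|F(\Gamma)|=0$, almost every translate of it avoids the given finite set.
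\end{proof}

For a disc $f$ and a ball $B$, let $\theta(f,B)\in[0,1]$ be the normalized length of $\{\zeta\in\p\bD\,|\,f(\zeta)\notin\ol B\}$. This quantity is lower semi-continuous under uniform convergence of $f$. The following proposition is the basic step of our construction. Its point is that the bound (b) does not depend on $\eps$.

\begin{prop}\label{key}
Let $u\in C^\infty(\ol B)$ be a solution and let $c<\min_{\ol B}u$. Let $f$ be a disc with $f(0)\in B$ and image $Z$. Let $\psi<0$ be plurisubharmonic near $\ol B$, equal to $-\infty$ on $Z$, and smooth outside $Z$. Then there are solutions $U_\eps\in C^\infty(\ol B)$, $\eps>0$, such that
\begin{enumerate}
\item[(a)] $u+\eps\psi\leq U_\eps\leq u$;
\item[(b)] $U_\eps(f(0))\leq\theta c+(1-\theta)\max_{\ol B}u$, where $\theta=\theta(f,B)$;
\item[(c)] $\liminf_{\eps\to0}\min_{\ol B}U_\eps\geq c$.
\end{enumerate}
\end{prop}

\begin{proof}
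Choose a smooth nondecreasing function $\tau(t)\geq\max\{t,c\}$ with $\tau(t)=c$ for $t\leq c-1$ and $\tau(t)=t$ for $t\geq\min_{\ol B}u$. The function $\tau(u+\eps\psi)$ equals $c$ near $Z\cap\ol B$, so it is smooth on $\ol B$. Let $U_\eps$ be the solution with these boundary values.

For large $M$, the boundary values lie between the subsolution $u+\max\{\eps\psi,-M\}$ and the solution $u$. The comparison principle gives (a).

Define $v$ on $\ol\bD$ by $v=\max\{U_\eps\circ f,c\}$ on $f^{-1}(\ol B)$ and $v=c$ elsewhere. Since $U_\eps=c$ on $Z\cap\p B$, the function $v$ is continuous. It is subharmonic on $\{v>c\}$, and hence on $\bD$. The sub-mean value inequality at $0$ gives (b).

Let $N_\eps=\{z\in B\,|\,u+\eps\psi\leq c\}$. These sets decrease to $Z\cap B$ as $\eps\to0$, so $|N_\eps|\to0$. Let $\rho_\eps$ be given by Lemma \ref{dirichlet}(2) for $N_\eps$. By superadditivity, $\max\{u+\eps\psi,c\}+\rho_\eps$ is a subsolution, and it lies below $U_\eps$ on $\p B$. Hence $U_\eps\geq c+\rho_\eps$, which gives (c).
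\end{proof}

\section{Entire solutions with prescribed singular sets}\label{sec4}

To work on all of $\bC^n$, we need to pass from a ball to a larger one. We imitate the pushing of poles in Runge's theorem. The solution is first extended at the cost of some excess Monge-Amp\`ere mass. That mass is then moved far away by shears, in the manner of \cite{RR,FR}.

\begin{lem}\label{runge}
Let $u\in C^\infty(\ol{B_R})$ be a solution, and let $r=R/(4\sqrt n)$, $R'>R$, and $\eta>0$. There is a solution $\tilde u\in C^\infty(\ol{B_{R'}})$ with $|\tilde u-u|<\eta$ on $\ol{B_r}$ and $\tilde u\geq\min_{\ol{B_R}}u$ on $\ol{B_{R'}}$.
\end{lem}

\begin{proof}
Write $P_t=(\ol\bD_t)^n$, so that $\ol{B_r}\subset P_r$ and $P_{3r}\subset\ol{B_{3R/4}}$.

{\it 1.\,Extension as a subsolution.}

For $a>0$, let
$$F_a(s)=\int_{(7R/8)^2}^s(t^n+a)^{\frac1n}\,\frac{dt}{t}.$$
As $(sF_a')^n=s^n+a$, the function $F_a(|z|^2)$ is a smooth solution on $\bC^n\setminus\{0\}$. For large $a$ it is less than $u$ on $\ol{B_{3R/4}}$ and greater than $u$ on $\p B_R$. Put $w=\max\{u,F_a(|z|^2)\}$ in $B_R$ and $w=F_a(|z|^2)$ outside. Then $w$ is an entire subsolution, $w=u$ on $P_{3r}$, and $w\geq\min u$. Since $F_a'(s)=1+O(s^{-n})$ and $n\geq2$, we also have $w\leq|z|^2+C$ for some $C$.

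{\it 2.\,Localization of the excess mass.}

For small $\gamma>0$, and with $\arg$ taking values in $(-\pi,\pi]$, define
$$A_1=\{2r+\gamma\leq|\zeta|\leq3r,\ |\arg\zeta|\geq\gamma\},\qquad A=\ol\bD_{2r}\cup A_1,\qquad L=A^n\setminus P_{2r}.$$
The sets $A$ and $L$ are compact, and $\bC\setminus A$ is connected. Let $\mathcal V$ be the family of entire subsolutions $V$ with $V\leq|z|^2+C$ on $\bC^n$ and $V\leq u$ on $L$. It contains $w$ and is closed under maxima. Let $W$ be the upper semi-continuous regularization of $\sup\mathcal V$.

By Choquet's lemma, some sequence $V_k\in\mathcal V$ increases to $W$ almost everywhere. Thus $W\geq w$ is a subsolution, and $W\leq u$ almost everywhere on $L$. For a ball $B\Subset\bC^n\setminus L$, the comparison principle shows that the functions $\hat V_k$ of Lemma \ref{balayage} belong to $\mathcal V$ and increase. They too converge to $W$ almost everywhere. Hence $W$ is a solution on $\bC^n\setminus L$.

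Let $z\in\p P_{5r/2}$ and $0<s<r/4$. The ball $z+B_s$ lies in $P_{3r}\setminus P_{2r}$. The sub-mean value inequality gives
$$W(z)\leq\sup_{z+B_s}u+C'\,\frac{|P_{3r}\setminus A^n|}{|B_s|},$$
with $C'$ independent of $s$ and $\gamma$. Choosing first $s$ and then $\gamma$ small, we get $W\leq u+\eta/2$ on $\p P_{5r/2}$. By comparison,
\begin{equation}\label{Wclose}
u\leq W\leq u+\eta/2\quad\text{on }P_{5r/2}.
\end{equation}

{\it 3.\,Removal of $L$.}

Fix $T>R'+3r$. By Runge's theorem, there are polynomials $\chi$ that tend uniformly to $0$ on a fixed neighborhood of $\ol\bD_{2r}$ and to $T$ on a fixed neighborhood of $A_1$. Consider the automorphism $\Phi=\Phi_2\circ\Phi_1$ of Jacobian one, where
$$\Phi_1(z)=z+\big(\chi(z_1)+\dots+\chi(z_{n-1})\big)e_n,\qquad\Phi_2(z)=z+\chi(z_n)e_1.$$
Then $\Phi^{-1}$ tends to the identity uniformly on $P_r$. Let $z\in L$. If $z_k\in A_1$ for some $k<n$, the last coordinate of $\Phi(z)$ has modulus at least $T-3r-o(1)$. Otherwise $z_n\in A_1$ and $\Phi_1(z)=z+o(1)$, and the same bound holds for the first coordinate of $\Phi(z)$. These estimates are uniform on $L$.

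So we can choose $\chi$ such that $\Phi(L)\cap\ol{B_{R'}}=\emptyset$ and, by \eqref{Wclose}, $|W\circ\Phi^{-1}-u|<\eta$ on $\ol{B_r}$. The function $W\circ\Phi^{-1}\geq\min u$ is a bounded solution near $\ol{B_{R'}}$. By Lemma \ref{balayage}, it is the decreasing limit in $B_{R'}$ of solutions $U_k\in C^\infty(\ol{B_{R'}})$. By compactness, $U_k<u+\eta$ on $\ol{B_r}$ for large $k$, and we take $\tilde u=U_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We split the proof into four parts. The first is a variant of the translation argument in \cite{BT}.

{\it 1.\,Necessity.}

Suppose that $S=\Sing(u)$ has a compact component. In a locally compact Hausdorff space, a compact component is contained in a compact open set. Hence there is an open set $U\Subset\Omega$ with $U\cap S\neq\emptyset$ and $\p U\cap S=\emptyset$.

We first show that $u$ is bounded on $U$. Let $v=2|z|^2-M$, where $M$ is chosen so that $v<u$ near $\p U$ and $|\{u=v\}|=0$. The functions $u$ and $\max\{u,v\}$ agree near $\p U$. By regularization and Stokes' theorem, their Monge-Amp\`ere measures have the same mass on $U$. Since $\{u<v\}$ is open, Lemma \ref{classD}(3) gives
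$$|U|=\int_U\MA(\max\{u,v\})\geq|U\cap\{u>v\}|+2^n|U\cap\{u<v\}|.$$
So the open set $U\cap\{u<v\}$ has measure zero, and $u\geq v$ on $U$.

For small $h\in\bC^n$, the function $\frac12\left(u(z+h)+u(z-h)\right)$ is a subsolution on $U$. It is at most $u+C|h|^2$ near $\p U$, where $u$ is smooth. By comparison, the same inequality holds on $U$. Thus $D^2u\leq2CI$ in the sense of distributions. Together with $\Delta u\geq0$, this gives $u\in W^{2,\infty}_{loc}(U)$. By \cite{BD}, $u$ is smooth on $U$, which is a contradiction.

{\it 2.\,The inductive scheme.}

Now suppose that $S$ has no compact component. Since $\Omega$ is pseudoconvex and $n\geq2$, all components of $\bC^n\setminus\Omega$ are unbounded. Each component of $S$ is unbounded or accumulates at $\p\Omega$. Hence all components of the closed set $S\cup(\bC^n\setminus\Omega)$ are unbounded, and it suffices to treat $\Omega=\bC^n$. If $S=\emptyset$, take $u=|z|^2$. Otherwise we may assume $0\in S$.

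For $j\geq1$, let $\cB_j$ be the ball of radius $(4\sqrt n)^j$ about the origin, and set
$$K_0=\emptyset,\qquad K_j=\left\{z\in\ol{\cB_j}\,\big|\,\dist(z,S)\geq1/j\right\}.$$
Choose points $p_j\in S\cap\cB_j$ such that every point of $S$ is the limit of a subsequence of $(p_j)$.

We construct solutions $u_j\in C^\infty(\ol{\cB_{j+1}})$, starting from $u_1=1+|z|^2$. Given $u_1,\dots,u_j$, let $\sigma_j=\sigma(u_j,\inter K_j,K_{j-1})$ be as in Lemma \ref{savin}, and fix
$$0<\eta_j\leq2^{-j-1}\min\{1,\sigma_1,\dots,\sigma_j\}.$$
Lemma \ref{runge} gives a solution $\tilde u_j\in C^\infty(\ol{\cB_{j+2}})$ with $|\tilde u_j-u_j|<\eta_j$ on $\ol{\cB_j}$. We will choose a disc $f_j$ with complete pluripolar image $Z_j$ such that
\begin{equation}\label{disccond}
Z_j\cap K_j=\emptyset,\qquad q_j:=f_j(0)\in\cB_j,\qquad|q_j-p_j|<1/j.
\end{equation}
We apply Proposition \ref{key} on $\cB_{j+2}$ to $\tilde u_j$ and $f_j$, with a function $\psi_j$ and a constant $c_j$ specified below. Then we put $u_{j+1}=U_{\eps_j}$, where $\eps_j\leq2^{-j}$ is so small that $\eps_j|\psi_j|\leq\eta_j$ on $K_j$. By (a),
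\begin{equation}\label{step}
u_j-\eta_j+\eps_j\psi_j\leq u_{j+1}\leq u_j+\eta_j\ \text{ on }\ol{\cB_j},\qquad|u_{j+1}-u_j|\leq2\eta_j\ \text{ on }K_j.
\end{equation}

On each $\cB_k$, the sequence $(u_j+2^{-j})_{j\geq k}$ is therefore decreasing. Call its limit $u$. The convergence is uniform on every $K_j$, and
$$|u-u_j|\leq\sum_{i\geq j}2\eta_i\leq\sigma_j\quad\text{on }K_j.$$
So $u$ is a continuous solution on $\inter K_j$, and by Lemma \ref{savin} it is smooth near $K_{j-1}$. Hence $u$ is smooth on $\bC^n\setminus S$.

{\it 3.\,Choice of the discs.}

The component of $S$ through $p_j$ is unbounded and misses $K_j$. Thus $p_j$ lies in the unbounded component of $\bC^n\setminus K_j$. By the Weierstrass theorem, there is a polynomial map $\gamma:\bC\to\bC^n$ with
$$\gamma(0)=p_j,\qquad\gamma(1)\notin\ol{\cB_{j+2}},\qquad\gamma([0,1])\cap K_j=\emptyset.$$
Compose $\gamma$ with a conformal map, fixing $0$, from $\bD$ onto a thin ellipse around $[0,1]$. Then perturb the resulting disc by Lemma \ref{discs}. We obtain a disc $f_j$ that satisfies \eqref{disccond} and whose image is not contained in $\ol{\cB_{j+2}}$. By the maximum principle, $\theta(f_j,\cB_{j+2})>0$. In view of (b), we can take $c_j$ so negative that, whatever $\eps_j$ is,
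\begin{equation}\label{deep}
u_{j+1}(q_j)\leq-j.
\end{equation}
Let $\phi_j$ be given by Lemma \ref{coltoiu} for $Z_j$. After subtracting a constant and scaling, we may assume that $\phi_j<0$ on $\ol{\cB_{j+2}}$ and $\|\phi_j\|_{L^1(\cB_{j+2})}\leq2^{-j}$. We take $\psi_j=-\log(1-\phi_j)$.

{\it 4.\,Verification of the equation and of the singular set.}

The sum $\Psi_k=\sum_{j\geq k}\phi_j$ is negative, integrable and plurisubharmonic on $\cB_k$. For $j\geq k$ we have $\psi_j\geq-\log(1-\Psi_k)$. Summing the lower bounds in \eqref{step} and using $\sum\eps_j\leq1$, we get
$$u\geq\min_{\ol{\cB_k}}u_k-1-\log(1-\Psi_k)\quad\text{on }\cB_k.$$
By Lemma \ref{classD}, $u\in\cD(\bC^n)$. Since $u$ is locally a decreasing limit of smooth solutions, $\MA(u)=dV$. Finally, \eqref{deep} gives $u(q_j)\leq1-j$, and every point of $S$ is the limit of a subsequence of $(q_j)$. So $u$ is unbounded near each point of $S$, and $\Sing(u)=S$.
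\end{proof}

In the proof above the boundary values had to be lowered by a large amount, because $\theta(f_j,\cB_{j+2})$ may be very small. The local maximum property provides discs with $\theta$ close to one.

\begin{proof}[Proof of Theorem \ref{main2}]
If $S=\emptyset$, take $u=1+|z|^2$. Otherwise assume $0\in S$. We run the scheme of Part 2 above, with the additional requirement
$$\mu_j:=\min_{\ol{\cB_{j+1}}}u_j>0.$$
We also take $\eta_j\leq2^{-j-2}\min\{\mu_1,\dots,\mu_j\}$, and we put $K_j'=K_j\cup\{p_1,\dots,p_j\}$. By Lemma \ref{runge}, we may assume $\tilde u_j\geq\mu_j$.

{\it 1.\,Choice of the discs.}

On $\bC^n\setminus K_j$, let $\phi$ be $-1$ outside $\ol{\cB_{j+2}}$ and $0$ elsewhere. Let $v$ be the plurisubharmonic function associated with $\phi$ in Lemma \ref{poletsky}. Constant discs show that $v=-1$ outside $\ol{\cB_{j+2}}$. Since $v$ is defined near $S$, the local maximum property with $K=\ol{\cB_{j+3}}$ gives $v(p_j)=-1$.

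Thus there are discs $f$ in $\bC^n\setminus K_j$ with $f(0)=p_j$ and $\theta(f,\cB_{j+2})$ arbitrarily close to $1$. By Lemma \ref{discs}, we find a disc $f_j$ with complete pluripolar image $Z_j$ that satisfies \eqref{disccond} and
$$Z_j\cap K_j'=\emptyset,\qquad\big(1-\theta(f_j,\cB_{j+2})\big)\max_{\ol{\cB_{j+2}}}\tilde u_j<1/j.$$
Let $\psi_j$ be given by Lemma \ref{coltoiu} for $Z_j$, normalized to be negative on $\ol{\cB_{j+2}}$, and fix $0<c_j<\min\{\mu_j,1/j\}$. Choose $\eps_j$ so small that $\eps_j|\psi_j|\leq\eta_j$ on $K_j'$ and, by (c), $\mu_{j+1}>0$. By (b), $u_{j+1}(q_j)\leq2/j$.

{\it 2.\,Properties of the limit.}

The limit $u$ is nonnegative, so it is a locally bounded entire solution. As before, it is smooth outside $S$. Since $u(q_j)\leq2/j+2^{-j}$, the lower limit of $u$ is zero at every point of $S$. On the other hand, \eqref{step} gives
$$u\geq\mu_i-\sum_{j\geq i}2\eta_j\geq\mu_i/2\quad\text{on }K_i'.$$
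Hence $u>0$ outside $S$ and at every $p_i$. In particular $u$ is discontinuous at every $p_i$. These points are dense in $S$, so $\Sing(u)=S$.
\end{proof}

\section{Continuous solutions with thin singular sets}\label{sec5}

For a continuous limit, the perturbations must be small in the supremum norm. A small change of the boundary values can travel along a disc if the solution is already almost harmonic on it. We show that after the perturbation, the solution is as close to harmonic as we please on a slightly smaller piece of the disc. So the process can be repeated with a nearby disc and a smaller perturbation.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $E'=E\cap\ol\bD_3$, which we may assume nonempty. Fix $a\in(0,1]$. Extend the function $\Lambda$ of Lemma \ref{lmp} to an element of $C_c^\infty(\bC)$. In this section $\cB_j$ denotes the ball $B_{1+1/j}$. To a function $g_j$ on $\bC$ we associate the map $G_j(\zeta)=(\zeta,g_j(\zeta),0,\dots,0)$.

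{\it 1.\,Planar domains and constants.}

Let $V$ be a bounded open neighborhood of $E'$. By Runge's theorem there is a rational function $R$ with $|R|<1$ on $E'$ and $|R|>1$ on $\p V$. We may assume that $1$ is a regular value of $|R|$. The components of $\{|R|\leq1\}$ that meet $E'$ form a smoothly bounded compact neighborhood of $E'$ in $V$. In this way we obtain rational functions $R_j$ and corresponding compact sets $D_j$ with
$$D_{j+1}\subset\inter D_j,\qquad\bigcap_jD_j=E'.$$

No component $D$ of $D_j$ lies in $\bD_3$. Otherwise $D\cap E$ would be a nonempty compact open subset of $E$, and $E$ would have a compact component. Let $\omega_j\in C(D_j)$ be harmonic in the interior, with boundary values $\min\{1,(|\zeta|-2)_+\}$. It follows that $0<\omega_j\leq1$ on $\inter D_j$. Define positive constants
$$\delta_j=2^{-j},\qquad r_j=\dist(E',\p D_{j+1}),\qquad\eta_j=\min\Big\{\frac{\delta_j}4\min_{D_{j+2}}\omega_{j+1},\ \frac{r_j^2}j\Big\}.$$
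Note that $r_j\to0$.

We construct functions $g_j\in C_c^\infty(\bC)$, holomorphic in $\inter D_j$, and solutions $u_j\in C^\infty(\ol{\cB_j})$ with the following property. There is a function $h_j$, harmonic near the compact set $Y_j=D_{j+1}\cap G_j^{-1}(\ol{\cB_j})$, such that
\begin{equation}\label{almost}
|u_j\circ G_j-h_j|<\eta_j\quad\text{on }Y_j.
\end{equation}
To start, take $g_1=0$, $h_1=0$, and
$$u_1=t|z_1|^2+t^{-1}|z_2|^2+|z_3|^2+\dots+|z_n|^2,\qquad0<t<\eta_1/4.$$
In Parts 2--4 we pass from $j$ to $j+1$.

{\it 2.\,The new graph and the new solution.}

Let $\chi\in C_c^\infty(\inter D_j)$ be equal to $1$ near $D_{j+1}$. Let $Q$ be a rational function close to $g_j$ on a neighborhood of the support of $\chi$. For small $\kappa>0$, set
$$g_{j+1}=g_j+\chi\cdot\left(Q-g_j+\kappa\,\Lambda\circ R_{j+1}\right).$$
This function is smooth, since $\Lambda\circ R_{j+1}$ vanishes near the poles of $R_{j+1}$. It is holomorphic in $\inter D_{j+1}$, so $\bar\p g_{j+1}$ vanishes to infinite order on $D_{j+1}$. Write
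$$G=G_{j+1},\quad X=D_{j+1}\cap G^{-1}(\ol{\cB_j}),\quad X_b=X\cap G^{-1}(\p\cB_j),\quad q=u_j\circ G.$$
By \eqref{almost} and compactness, we can choose $Q$ and $\kappa$ so that $h_j$ is defined near $X$ and
\begin{equation}\label{newgraph}
\|g_{j+1}-g_j\|_{C^j}\leq a2^{-j-3},\qquad|q-h_j|<\eta_j\ \text{ on }X.
\end{equation}

Near each of its points, the compact set $Z=G(D_{j+1})$ is the preimage of $\Gamma$ under the holomorphic map
$$z\mapsto\left(R_{j+1}(z_1),\ \kappa^{-1}(z_2-Q(z_1)),\ z_3,\dots,z_n\right).$$
Hence $Z$ is locally complete pluripolar. Let $\psi$ be given by Lemma \ref{coltoiu} for $Z$, normalized to be negative on $\ol{\cB_j}$. Choose a smooth nondecreasing function $\tau(t)\geq\max\{t,-\delta_j\}$ with $\tau(0)=0$ and $\tau(t)=-\delta_j$ for $t\leq-1$. Let $U_\eps\in C^\infty(\ol{\cB_j})$ be the solution with boundary values $u_j+\tau(\eps\psi)$. By comparison,
\begin{equation}\label{sandwich}
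u_j+\max\{\eps\psi,-\delta_j\}\leq U_\eps\leq u_j.
\end{equation}

{\it 3.\,An upper bound on the graph.}

Let $\cF$ be the family of continuous subharmonic functions $v$, each defined near $X$, such that
$$v\leq q\ \text{ on }X,\qquad v\leq q-\delta_j\ \text{ on }X_b.$$
Let $h=\sup\cF$ on $X$. This function does not depend on $\eps$. Extend $U_\eps$ smoothly across $\p\cB_j$. The Laplacian of $U_\eps\circ G$ is positive on $X$, and hence near $X$. Moreover, $U_\eps=u_j-\delta_j$ on $Z\cap\p\cB_j$. So $U_\eps\circ G\in\cF$, and
\begin{equation}\label{upper}
U_\eps\circ G\leq h\quad\text{on }X.
\end{equation}

We claim that $h$ is harmonic near $Y_{j+1}$. For $v\in\cF$, the function $v-h_j+\delta_j\omega_{j+1}$ is continuous on $X$ and subharmonic in $\inter X$. Every point of $\p X$ lies either in $X_b$ or in $\p D_{j+1}\cap\ol\bD_2$, and $\omega_{j+1}=0$ on the latter set. By \eqref{newgraph}, the function is at most $\eta_j$ on $\p X$, and hence on $X$. Therefore
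$$h\leq q+2\eta_j-\delta_j\omega_{j+1}\quad\text{on }X.$$
In particular, $h\leq q-\eta_j$ on the open set
$$O=\left\{\zeta\in\inter D_{j+1}\,\big|\,G(\zeta)\in\cB_j,\ \delta_j\omega_{j+1}(\zeta)>3\eta_j\right\}.$$
By the choice of $\eta_j$, this set contains $Y_{j+1}$. Take a closed round disc in $O$ on which the oscillation of $q$ is less than $\eta_j$. The Poisson modification of any $v\in\cF$ on this disc stays below $q$, so it belongs to $\cF$. Since $\cF$ is also closed under maxima, Perron's argument shows that $h$ is harmonic in $O$.

{\it 4.\,A matching lower bound.}

Let $\eta=\eta_{j+1}/4$. As $h$ is continuous on the compact set $Y_{j+1}$, there is $v\in\cF$ with $v>h-\eta$ on $Y_{j+1}$. By mollifying $v$ and adding a small multiple of $|\zeta|^2$ and a constant, we get a smooth strictly subharmonic function $\tilde v$ near $X$ with $v-2\eta\leq\tilde v\leq v-\eta$ on $X$. Consider the barrier
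$$\beta(z)=\tilde v(z_1)+M\left(|z_2-g_{j+1}(z_1)|^2+|z_3|^2+\dots+|z_n|^2\right).$$
On $G(X)=Z\cap\ol{\cB_j}$, its complex Hessian is positive definite with determinant $M^{n-1}\tilde v_{\zeta\bar\zeta}$. Fix $M$ so large that this determinant exceeds $1$. We have $\beta<u_j$ on $G(X)$ and $\beta<u_j-\delta_j$ on $G(X_b)$. So $G(X)$ has a bounded open neighborhood $N$ such that $\beta$ is a subsolution near $\ol N$ and
$$\beta<u_j\ \text{ on }\ol N\cap\ol{\cB_j},\qquad\beta<u_j-\delta_j\ \text{ on }\ol N\cap\p\cB_j.$$

The compact set $\p N\cap\ol{\cB_j}$ misses $Z$, so $\psi$ is bounded on it. By \eqref{sandwich}, $\beta\leq U_\eps$ on the whole boundary of $N\cap\cB_j$ when $\eps$ is small. The comparison principle extends this inequality to $N\cap\cB_j$. Together with \eqref{upper}, we obtain
$$h-3\eta\leq U_\eps\circ G\leq h\quad\text{on }Y_{j+1}.$$
Thus for every sufficiently small $\eps$, the functions $u_{j+1}=U_\eps$ and $h_{j+1}=h$ satisfy \eqref{almost} with $j+1$ in place of $j$.

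We impose one more condition on $\eps$. For $i\leq j$, put $Z_i=G_i(D_i)$ and
\begin{align*}
\Omega_i&=\left\{z\in B_1\,\big|\,\dist(z,Z_i)>2^{-i}\right\},\\
K_i&=\left\{z\,\big|\,|z|\leq1-2^{-i},\ \dist(z,Z_i)\geq2^{1-i}\right\}.
\end{align*}
Let $\sigma_i=\sigma(u_i,\Omega_i,K_i)$ be as in Lemma \ref{savin}. By \eqref{newgraph}, $Z$ lies within distance $2^{-i-2}$ of $Z_i$, so $\psi$ is bounded on $\Omega_i$. By \eqref{sandwich}, we can take $\eps$ so small that
\begin{equation}\label{protect}
|u_{j+1}-u_j|\leq2^{-j}\sigma_i\quad\text{on }\Omega_i,\qquad i=1,\dots,j.
\end{equation}
This completes the induction.

{\it 5.\,The limit and its singular set.}

By \eqref{newgraph}, $g_j$ converges in $C^\infty$ to a function $g$ supported in $D_1$ with $\|g\|_{C^1}\leq a$. Let $G_\infty$ be the associated map. By \eqref{sandwich}, $0\leq u_j-u_{j+1}\leq2^{-j}$. Hence $u_j$ decreases uniformly on $\ol{B_1}$ to a continuous solution $u$, which is then also a viscosity solution.

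By \eqref{protect}, $|u-u_i|\leq\sigma_i$ on $\Omega_i$, so $u$ is smooth near $K_i$. The sets $Z_i$ converge to $G_\infty(E')$ in the Hausdorff distance. Hence each point of $B_1\setminus G_\infty(E)$ lies in $K_i$ for large $i$, and $\Sing(u)\subset G_\infty(E)$.

Conversely, let $\zeta_0\in E$ with $p=G_\infty(\zeta_0)\in B_1$, and suppose that $u$ is smooth near $p$. Apply Lemma \ref{savin} with $v=u$ and $w=u_j$. For large $j$, the Hessians of $u_j$ are uniformly bounded on a fixed ball about $p$. Since $\det(\pbp u_j)=1$, we have $\pbp u_j\geq cI$ on this ball, with $c>0$ independent of $j$.

For large $j$, the set $\{|\zeta-\zeta_0|\leq r_j\}$ lies in $Y_j$, and $G_j$ maps it holomorphically into this ball. As $|G_j'|\geq1$, we have $(u_j\circ G_j)_{\zeta\bar\zeta}\geq c$ there. Combining this with \eqref{almost}, we get
$$cr_j^2\leq\frac1{2\pi}\int_0^{2\pi}(u_j\circ G_j)(\zeta_0+r_je^{it})\,dt-(u_j\circ G_j)(\zeta_0)\leq2\eta_j\leq\frac{2r_j^2}j.$$
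This is impossible for large $j$. Hence $\Sing(u)=B_1\cap G_\infty(E)$.
\end{proof}

\end{document}
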